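\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\oO}{\overline{\Omega}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Comparison principle for Bellman equations with square-root degeneracy,
and applications to pathwise uniqueness and ergodic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the comparison principle, with no boundary data, for Bellman and Isaacs
equations in invariant domains when the diffusion coefficient behaves like the
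square root of the distance from the boundary. The domain may have corners, the
operator may degenerate arbitrarily in the interior, and no Feller condition is
imposed, so the associated diffusion may hit the boundary. The proof rests on a
new Lyapunov function for the diagonal in the doubled variables. The same
function gives a multidimensional theorem of Yamada--Watanabe type. In particular
we settle Swart's problem on pathwise uniqueness in the unit ball, and obtain
pathwise uniqueness for Wright--Fisher, catalytic branching and Wishart
equations with attainable boundary. We also prove a Liouville theorem and solve
the ergodic equation at this critical degeneracy, with convergence of the small
discount approximation up to the boundary.
\end{abstract}

\section{Introduction}

This paper is about the Hamilton--Jacobi--Bellman operator
\begin{equation}\label{H}
H[u]:=\sup_{\al\in A}\big(-L_\al u-l(x,\al)\big),\qquad
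L_\al u:=b(x,\al)\cdot Du+\tr\big(a(x,\al)D^2u\big),
\end{equation}
with $a=\sigma\sigma^T$, in a domain $\Omega\subset\R^n$ whose closure is
invariant for the controlled diffusion
\begin{equation}\label{sys}
dX_t=b(X_t,\al_t)\,dt+\sqrt2\,\sigma(X_t,\al_t)\,dW_t .
\end{equation}
Invariance forces $a$ to degenerate in the normal direction. Bardi, Cesaroni and
Rossi \cite{BCR} proved Liouville theorems and solved the ergodic problem for
such operators when $\sigma$ is H\"older continuous with exponent $\beta>1/2$,
the drift points inward, and the operator is nondegenerate in the interior. In
their setting $-\log d$ is a Lyapunov function, $d$ being the distance from
$\partial\Omega$, and the boundary is never reached.

A smooth matrix $a$ that degenerates on $\partial\Omega$ does so, in general, to
first order. Then $\sigma$ behaves like $\sqrt d$, which is the excluded exponent
$\beta=1/2$. This is the case of the Heston and Wishart models in finance, and of
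the Wright--Fisher and branching diffusions in biology. Unless the inward drift
is large (Feller's condition), the process hits the boundary and no Lyapunov
function can keep it away from the singularity of $\sigma$. The usual doubling of
variables \cite{CIL} and It\^o's uniqueness proof both break down, because
$|\sigma(x)-\sigma(y)|^2$ can be of order $|x-y|$ instead of $|x-y|^2$.

Our first main result is that the comparison principle holds nevertheless, for
semicontinuous sub- and supersolutions satisfying the equation up to the
boundary. For a smooth domain, a smooth matrix $a\geq0$ on $\oO$ and a Lipschitz
drift, the hypotheses are
\begin{equation}\label{intro}
a\,Dd=0\ \text{ and }\ L_\al d\geq0\ \text{ on }\partial\Omega,\qquad\quad
L_\al d+\frac{a\,Dd\cdot Dd}{d}\geq\kappa>0\ \text{ near }\partial\Omega .
\end{equation}
The first two conditions are necessary for invariance. The third only says that
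the normal drift and the leading term of the normal diffusion do not vanish
together. We show by an example that comparison can fail if it is violated at a
single point. No ellipticity is required, and corners and Isaacs operators are
allowed.

The earlier theory at this exponent is mainly of two kinds. One can impose
conditions of Feller or Lyapunov type at the boundary, see \cite{CPD,PR}, and
\cite{BCR,CCR} for $\beta>1/2$. Or one can exploit linearity and a specific
structure of the principal part. This leads to Schauder estimates
\cite{DH,BP,EM} and to uniqueness in law \cite{ABBP,BP,DP}. Maximum principles
for regular subsolutions of linear equations are in \cite{Fe}. For comparison
results on singular Bellman equations see also \cite{Am}, and the recent preprint
\cite{new} on weighted relaxed boundary conditions.

Our second main result is pathwise uniqueness for \eqref{sys}. In dimension one
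this is the theorem of Yamada and Watanabe \cite{YW}. In higher dimension the
test case is
\begin{equation}\label{swart}
dX_t=-cX_t\,dt+\sqrt{2(1-|X_t|^2)}\,dW_t,\qquad |X_t|\leq1 .
\end{equation}
Swart \cite{Sw} proved pathwise uniqueness for $c\geq1$ and left the range
$0<c<1$ open. DeBlassie \cite{DeB} reached $c>2(\sqrt2-1)$, and Larsson and
Pulido \cite{LP} extended his method to other diffusions in the ball. To our
knowledge the remaining range has been open since. We prove pathwise uniqueness
for all $c\geq0$. The same theorem covers multitype Wright--Fisher equations and,
for Lipschitz data, the branching systems whose uniqueness in law was proved in
\cite{ABBP,BP,DP}. It also covers the $p\times p$ Wishart equation with parameter
$\nu\geq p-1$ and initial rank at least $p-1$. Bru's pathwise result \cite{Bru}
requires $\nu\geq p+1$; see \cite{GM} for the associated eigenvalue system.

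Finally we return to the questions of \cite{BCR}. For $\beta=1/2$ their Liouville
theorem is false as stated: if $0<c<1$, the equation $x(1-x)u''+c(1-2x)u'=0$ has
the bounded solution $\int_0^x(t(1-t))^{-c}dt$ in $(0,1)$. We show that it becomes
true when the equation is imposed on $\oO$, and that in this class the ergodic
equation
\begin{equation}\label{cell}
H[\chi]=c\qquad\text{on }\oO
\end{equation}
is well posed for every strictly inward drift, however small.

The uniqueness results come from one Lyapunov function, which is attached to the
diagonal $\{x=y\}$ rather than to the boundary. Write $\Delta f=f(x)-f(y)$. When
the generator of two copies of \eqref{sys} acts on $|x-y|$, the bad term is
$(\Delta\sqrt d\,)^2/|x-y|$. We add to $|x-y|$ a large multiple $M|\Delta d|$. As
in \cite{YW}, the kink at $\Delta d=0$ costs little, provided it is rounded at
the right scale, which here is about $d\,|x-y|$. The sum has quadratic variation
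of order $M^2(\Delta\sqrt d\,)^2$ and size at most of order $M|x-y|$. Taking its
square root therefore produces a negative term that beats the bad one by a factor
$M$. Where the normal noise is weak, the inward drift takes over, after a
logarithmic change of the variable $d$. Changes of this variable by a power were
used in \cite{Sw,DeB}, and the use of a concave function to profit from noise is
familiar from the method of Ishii and Lions \cite{IL}.

Section \ref{main} contains the assumptions and the statements. The Lyapunov
function is built in Section \ref{sec:lyap}. Section \ref{sec:comp} proves the
comparison principle, checks the assumptions for smooth coefficients and gives
the counterexample. Section \ref{sec:path} treats pathwise uniqueness, and
Section \ref{sec:ergo} the Liouville property and the ergodic equation.

\section{Main results}\label{main}

The state space is a locally closed set $K\subseteq\R^n$, typically $K=\oO$. The
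control set is $A=A_1\times A_2$, with $A_1,A_2$ Borel subsets of Euclidean
spaces, and $b,\sigma,l$ are Borel functions on $K\times A$, $\sigma$ being an
$n\times r$ matrix. From now on
\[
H[u]:=\sup_{\al_1\in A_1}\inf_{\al_2\in A_2}\big(-L_\al u-l(x,\al)\big),\qquad
\cM[u]:=\inf_{\al\in A}(-L_\al u),
\]
so that \eqref{H} is the case in which $A_2$ is a point. The cost $l$ is locally
bounded and continuous in $x$, uniformly in $\al$.

Viscosity inequalities \emph{on $K$} are required at every point of $K$, boundary
points included. Thus a real valued $u\in USC(K)$ satisfies
$\lambda u+H[u]\leq c$ on $K$ if $\lambda u(x)+H[\varphi](x)\leq c$ whenever
$\varphi\in C^2(\R^n)$ and $u-\varphi$ has a local maximum relative to $K$ at
$x$. Supersolutions are defined symmetrically.

Our structure condition is local.

\medskip\noindent\textbf{(S)} \emph{For every $x_0\in K$ there are a neighborhood
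$O$ of $x_0$ in $K$, constants $B,\kappa>0$, and $N\geq0$ functions
$d_1,\dots,d_N\in C^3(\R^n)$, nonnegative on $O$ and vanishing at $x_0$, such
that the following holds on $O$ for all $\al\in A$. One has
$\sigma^TDd_i=\sqrt{d_i}\,s_i$ for some $s_i(x,\al)\in\R^r$, and}
\begin{equation}\label{S1}
\begin{array}{c}
b,\ \sigma,\ s_1,\dots,s_N\ \text{ are bounded by $B$ and $B$-Lipschitz for the
distance}\\[1mm]
\rho(x,y):=|x-y|+\sum_i\big|\sqrt{d_i(x)}-\sqrt{d_i(y)}\big|,
\end{array}
\end{equation}
\begin{equation}\label{S2}
L_\al d_i\geq-B\sqrt{d_i},\qquad L_\al d_i+|s_i|^2\geq\kappa,
\end{equation}
\begin{equation}\label{S3}
\forall\xi\in\R^N,\qquad
\Big|\sum_i\xi_is_i\Big|^2\geq\kappa\sum_i\xi_i^2|s_i|^2-B\sum_i\xi_i^2d_i .
\end{equation}

For $N=0$ this is the usual Lipschitz condition. Condition \eqref{S3} matters
only at corners, that is, for $N\geq2$. It holds if the $s_i$ are uniformly
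linearly independent, and also if $|s_i\cdot s_j|\leq C\sqrt{d_id_j}$ for
$i\neq j$. In the results on partial differential equations only $a$ enters, so
there the factor $\sigma$ may be chosen differently near each $x_0$.

For existence we need the invariance of $K$, in the form of the positive maximum
principle:
\begin{equation}\label{inv}
\varphi\in C^2\text{ has a local maximum relative to $K$ at }x
\quad\Longrightarrow\quad L_\al\varphi(x)\leq0\ \text{ for all }\al\in A .
\end{equation}

The main example is the closure of a \emph{domain with corners}. By this we mean
a bounded connected set $\Omega=\{d_1>0,\dots,d_q>0\}$ with
$\oO=\{d_1\geq0,\dots,d_q\geq0\}$, where the $d_i$ are smooth and, at each point
of $\oO$, those that vanish have linearly independent gradients. The faces are
$\Gamma_i:=\oO\cap\{d_i=0\}$. Smooth domains, cubes and simplices are of this
type.

\begin{proposition}\label{smooth}
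Let $\Omega$ be a domain with corners. Let $a(\cdot,\al)\geq0$ be bounded in
$C^4(\oO)$ and $b(\cdot,\al)$ be bounded in $C^{0,1}(\oO)$, uniformly in $\al$.
Suppose that there is $\kappa>0$ such that, for all $i$ and $\al$,
\begin{equation}\label{faces}
a\,Dd_i=0,\qquad L_\al d_i\geq0,\qquad
L_\al d_i+\frac{a\,Dd_i\cdot Dd_i}{d_i}\geq\kappa\qquad\text{on }\Gamma_i,
\end{equation}
the quotient being extended by continuity. Then \emph{(S)} and \eqref{inv} hold
on $K=\oO$.
\end{proposition}

\begin{theorem}\label{comparison}
Let $K$ be closed, let \emph{(S)} hold, and let $|a|+|b|^2\leq C(1+|x|^2)$.
\begin{enumerate}
\item[(i)] Let $\lambda>0$. If $u\in USC(K)$ and $v\in LSC(K)$ are a bounded
subsolution and a bounded supersolution of
\begin{equation}\label{disc}
\lambda u+H[u]=0\qquad\text{on }K,
\end{equation}
then $u\leq v$.
\item[(ii)] Let $u\in USC(K\times[0,T))$ and $v\in LSC(K\times[0,T))$ be a
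subsolution and a supersolution of $u_t+H[u]=0$ on $K\times(0,T)$, with
polynomial growth in $x$ uniformly in $t$. If $u\leq v$ at $t=0$, then $u\leq v$.
\item[(iii)] If \eqref{inv} holds and $l$ is bounded, then for each $\lambda>0$
equation \eqref{disc} has a unique bounded solution $u_\lambda\in C(K)$.
\end{enumerate}
\end{theorem}

The probabilistic counterpart is the following. Filtrations satisfy the usual
conditions.

\begin{theorem}\label{pathwise}
Let $b,\sigma$ satisfy \emph{(S)}. Let $X,X'$ be continuous adapted $K$-valued
solutions of \eqref{sys} on the same filtered probability space, with the same
Brownian motion and the same progressively measurable control. If $X_0=X'_0$
almost surely, then almost surely $X_t=X'_t$ for all $t\geq0$.
\end{theorem}

For the ergodic problem we take a domain with corners, a strictly inward drift
and, as in \cite{BCR}, ellipticity in the interior:
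\begin{equation}\label{inward}
\inf_{\al\in A}L_\al d_i>0\ \text{ on }\Gamma_i\ \text{ for all }i,\qquad\quad
\inf_{\al\in A,\,|\xi|=1}a(x,\al)\xi\cdot\xi>0\ \text{ for all }x\in\Omega .
\end{equation}

\begin{theorem}\label{ergodic}
Let $\Omega$ be a domain with corners and let \emph{(S)}, \eqref{inv},
\eqref{inward} hold with $K=\oO$. Then every subsolution of $\cM[w]=0$ on $\oO$
is constant. There is a unique $c\in\R$ for which \eqref{cell} has a solution
$\chi\in C(\oO)$, and $\chi$ is unique up to an additive constant. For every
$\tilde x\in\Omega$, as $\lambda\to0^+$,
\[
\lambda u_\lambda\to-c,\qquad u_\lambda-u_\lambda(\tilde x)\to\chi-\chi(\tilde x)
\qquad\text{uniformly on }\oO .
\]
\end{theorem}

\begin{remark}
Suppose that Feller's condition holds, in the form $L_\al\log d_i\geq-C$ in
$\Omega$ for all $i,\al$. Then the upper semicontinuous extension of a bounded
subsolution in $\Omega$ is a subsolution on $\oO$. Indeed, a strict maximum point
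of $u-\varphi$ on the boundary is a limit of interior maximum points of
$u-\varphi+\eps\sum_i\log d_i$. The same applies to supersolutions, so in this
case uniqueness holds among bounded solutions in the open set, as in \cite{BCR}.
Theorem \ref{ergodic} complements the results of \cite{BCR} and does not contain
them, since there the coefficients need only be H\"older continuous in the
interior.
\end{remark}

\section{Lyapunov functions}\label{sec:lyap}

For a $C^2$ function $F(x,y)$ and $\al\in A$, let $\Sigma$ be the $2n\times r$
matrix with blocks $\sigma(x,\al)$, $\sigma(y,\al)$, and set
\[
\cL_\al F:=b(x,\al)\cdot D_xF+b(y,\al)\cdot D_yF+\tr(\Sigma\Sigma^TD^2F),\qquad
\cN_\al F:=\Sigma^TDF\in\R^r .
\]
Thus $\cL_\al$ is the generator of two solutions of \eqref{sys} driven by the
same noise. We usually drop the index $\al$. The operator $\cN$ is a derivation,
and for $F=(F_1,\dots,F_k)$
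\begin{equation}\label{chain}
\cL(\Theta\circ F)=\sum_j\partial_j\Theta\,\cL F_j
+\sum_{j,j'}\partial_{jj'}\Theta\;\cN F_j\cdot\cN F_{j'} .
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{polar}
Assume \emph{(S)}. Every $x_0\in K$ has a compact neighborhood $O$ in $K$ with
the following property. For every $\eta>0$ there is a function $\Psi$, of class
$C^2$ near $O\times O$, such that on $O\times O$
\[
0\leq\Psi\leq1,\qquad\Psi(x,x)\leq\eta,\qquad
\Psi(x,y)\geq\tfrac12\ \text{ if }|x-y|\geq\eta,\qquad
\sup_{\al\in A}\cL_\al\Psi\leq\eta .
\]
\end{proposition}

\subsection{A change of the normal variable}

For $0<\eps<e^{-5}$ and $0\leq t\leq e^{-5}$ put
\[
\Lambda:=\log\frac1\eps,\qquad\ell(t):=\log\frac1{t+\eps}\in[4,\Lambda],\qquad
h(t):=\int_0^t\sqrt{\ell(\tau)}\,d\tau,\qquad g(t):=\sqrt{t\,\ell(t)} .
\]
Note that $g=\sqrt t\,h'$, and that $h$ and $g^2=t\ell$ extend smoothly across
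$t=0$.

\begin{lemma}\label{scalar}
The functions $h'$ and $th''$ are nonincreasing, $|th''|\leq1$, $g^2$ is concave
and $0\leq(g^2)'\leq\ell$. Moreover, for $0\leq t'\leq t\leq e^{-5}$,
\begin{gather}
\sqrt t-\sqrt{t'}\leq g(t)-g(t'),\qquad
\sqrt t\,\big(g(t)-g(t')\big)\leq h(t)-h(t'),\label{s1}\\
\sqrt t\,\big(h'(t')-h'(t)\big)\leq\sqrt\Lambda\,\big(\sqrt t-\sqrt{t'}\big),
\label{s2}\\
\big(h(t)-h(t')\big)\big(h'(t')-h'(t)\big)\geq\tfrac14\big(\sqrt t-\sqrt{t'}\big)^2
\qquad\text{if }t\geq\eps.\label{s3}
\end{gather}
\end{lemma}

\begin{proof}
The first assertions follow from
\[
h''=-\frac1{2(t+\eps)\sqrt\ell},\qquad(g^2)'=\ell-\frac t{t+\eps}.
\]
The derivative of $g$ with respect to $\sqrt t$ is
$h'+2th''\geq\sqrt\ell-1/\sqrt\ell\geq1$, which gives the first inequality in
\eqref{s1}. Since $\ell$ decreases,
\[
g(t)-g(t')\leq\sqrt{\ell(t)}\,(\sqrt t-\sqrt{t'}),\qquad
h(t)-h(t')\geq\sqrt{\ell(t)}\,(t-t').
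\]
Together with $t-t'\geq\sqrt t\,(\sqrt t-\sqrt{t'})$, this gives the second one.
The left-hand side of \eqref{s2} equals
$h'(t')(\sqrt t-\sqrt{t'})-(g(t)-g(t'))$, and \eqref{s2} follows. Finally
$(t+\eps)\sqrt\ell$ is increasing, so for $t\geq\eps$ we have
$h'(t')-h'(t)\geq(t-t')/(4t\sqrt{\ell(t)})$. Hence the product in \eqref{s3} is
at least $(t-t')^2/(4t)$.
\end{proof}

\subsection{The main estimate}

\begin{lemma}\label{key}
Assume \emph{(S)} and let $x_0\in K$. There are a compact neighborhood $O$ of
$x_0$ in $K$ and a constant $C_0$ such that, for each $\eps\in(0,e^{-5})$, some
positive function $S$, of class $C^2$ near $O\times O$, satisfies on $O\times O$
\begin{equation}\label{keyeq}
|x-y|\leq S\leq C_0\big(\sqrt\eps+\sqrt\Lambda\,|x-y|\big),\qquad
\sup_{\al\in A}\cL_\al\sqrt S\leq C_0\Lambda\sqrt S .
\end{equation}
\end{lemma}

\begin{proof}
Let $M\geq1$ be a constant to be fixed at the end. The letters $C,c$ denote
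positive constants that depend only on the data in (S), and not on $M$, $\eps$,
$\al$, $x$, $y$. Since $g^2(t)\leq t\log(1/t)$, we can shrink $O$, depending on
$M$ but not on $\eps$, so that it is compact and
\[
d_i\leq e^{-5},\qquad g^2(d_i)\leq\frac1{2M^2}\qquad\text{on }O .
\]
With the notation $\Delta f=f(x)-f(y)$, define
\begin{gather*}
U_i:=\Delta h(d_i),\qquad m_i:=M\big(g^2(d_i(x))+g^2(d_i(y))\big),\\
R:=\Big(\eps+|x-y|^2+\sum_iU_i^2\Big)^{1/2},\qquad P_i:=m_iR,\qquad
\Phi_i:=\big(U_i^2+P_i^2\big)^{1/2}.
\end{gather*}
The function $S$ will be a regularization of $R+M\sum_i\Phi_i$.

Let $\mu_i:=L_\al d_i$. It is bounded and $\rho$-Lipschitz by \eqref{S1}. When
$s_i$ and $\mu_i$ appear with no argument and outside $\Delta$, they are
evaluated at $x$. The estimates will involve
\[
t_i:=\max\{d_i(x),d_i(y)\},\qquad G_i:=\Delta g(d_i),\qquad
E:=\rho^2+\sum_i|s_i|^2G_i^2 .
\]
By \eqref{s1} and the choice of $O$,
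\begin{equation}\label{basic}
|\Delta\sqrt{d_i}|\leq|G_i|,\qquad t_iG_i^2\leq U_i^2\leq R^2,\qquad
m_i\leq\frac1M,\qquad m_i\leq2M\Lambda t_i .
\end{equation}

\medskip
Step 1. \emph{The functions $U_i$ and $R$.}\\
We have $\cN U_i=\Delta(g(d_i)s_i)=G_is_i+g(d_i(y))\Delta s_i$. Hence
\begin{equation}\label{NU}
|\cN U_i-G_is_i|^2\leq C\,\frac{m_i}M\,\rho^2\leq\frac{CE}{M^2}.
\end{equation}
Next, $L_\al h(d_i)=\mu_ih'(d_i)+|s_i|^2d_ih''(d_i)$, so that
\begin{align*}
\cL U_i={}&\mu_i^+\,\Delta h'(d_i)+|s_i|^2\,\Delta\big(d_ih''(d_i)\big)\\
&-\mu_i^-\,\Delta h'(d_i)+h'(d_i(y))\,\Delta\mu_i
+d_i(y)h''(d_i(y))\,\Delta|s_i|^2 .
\end{align*}
By Lemma \ref{scalar}, both terms on the first line have the sign opposite to
that of $U_i$. Each term on the second line is bounded in absolute value by
$C\sqrt\Lambda\rho$; for the first of them we use $\mu_i^-\leq B\sqrt{t_i}$ and
\eqref{s2}. Therefore
\begin{equation}\label{LU}
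U_i\,\cL U_i\leq|U_i|\Big(C\sqrt\Lambda\,\rho-\mu_i^+\,|\Delta h'(d_i)|\Big).
\end{equation}
Let $Z:=(x-y,U_1,\dots,U_N)$, so that $R^2=\eps+|Z|^2$. By \eqref{S1}, \eqref{NU}
and \eqref{LU} we have $|\cN Z|^2\leq CE$ and
$Z\cdot\cL Z\leq C\sqrt\Lambda\rho R$. Then \eqref{chain} gives
\begin{equation}\label{LR}
|\cN R|^2\leq CE,\qquad
\cL R\leq\frac{Z\cdot\cL Z+|\cN Z|^2}R\leq C\Lambda R+\frac{CE}R .
\end{equation}

\medskip
Step 2. \emph{The functions $\Phi_i$.}\\
The properties of $g^2$ in Lemma \ref{scalar} give
$L_\al g^2(d_i)\leq C\Lambda$ and
$|\sigma^TDg^2(d_i)|\leq B\ell(d_i)\sqrt{d_i}\leq B\sqrt\Lambda\,g(d_i)$. Thus
\[
\cL m_i\leq CM\Lambda,\qquad|\cN m_i|^2\leq CM\Lambda m_i .
\]
We combine this with \eqref{LR} and
$\cL P_i=R\,\cL m_i+m_i\,\cL R+2\,\cN m_i\cdot\cN R$, and bound the last product
by means of $\sqrt{M\Lambda m_iE}\leq M\Lambda R+m_iE/R$. The result is
\begin{equation}\label{LP}
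\cL P_i\leq CM\Lambda R+\frac{Cm_iE}R,\qquad
|\cN P_i|^2\leq CM\Lambda m_iR^2+Cm_i^2E .
\end{equation}
In the rest of this step we work where $\Phi_i>0$. Equivalently $t_i>0$, and so
$P_i>0$. There
\[
\cL\Phi_i=\frac{U_i\,\cL U_i+P_i\,\cL P_i}{\Phi_i}
+\frac{|P_i\,\cN U_i-U_i\,\cN P_i|^2}{\Phi_i^3}.
\]
The last term is at most three times
\[
\frac{B^2P_i^2G_i^2}{\Phi_i^3}+\frac{|\cN U_i-G_is_i|^2}{P_i}
+\frac{|\cN P_i|^2}{P_i}.
\]
The weight $m_i$ is chosen so that the first two terms are both under control.
Indeed, by \eqref{basic}, \eqref{NU} and \eqref{LP},
\[
\frac{P_i^2G_i^2}{\Phi_i^3}\leq\frac{P_i^2U_i^2}{t_i\Phi_i^3}
\leq\frac{P_i}{t_i}\leq2M\Lambda R,\qquad
\frac{|\cN U_i-G_is_i|^2+|\cN P_i|^2}{P_i}\leq CM\Lambda R+\frac{CE}{MR}.
\]
Using also \eqref{LU}, \eqref{LP} and
$\sqrt\Lambda\rho\leq M\Lambda R+E/(MR)$, we obtain
\begin{equation}\label{LPhi}
\cL\Phi_i\leq CM\Lambda R+\frac{CE}{MR}
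-\frac{|U_i|}{\Phi_i}\,\mu_i^+\,|\Delta h'(d_i)| .
\end{equation}
Since $\cN\Phi_i=(U_i\,\cN U_i+P_i\,\cN P_i)/\Phi_i$, we also get from
\eqref{NU} and \eqref{LP} that
\begin{equation}\label{NPhi}
\Big|\cN\Phi_i-\frac{U_i}{\Phi_i}G_is_i\Big|^2\leq C\Lambda R^2+\frac{CE}{M^2}.
\end{equation}

\medskip
Step 3. \emph{Regularization.}\\
We have $|\cN U_i|^2\leq Cm_i$ and $m_i\leq\Phi_i/\sqrt\eps$. With \eqref{LP},
this shows that $|\cN\Phi_i|^2\leq C_{\eps,M}\Phi_i$ for a constant depending on
$\eps$ and $M$. As in \cite{YW}, the divergence of $\int_0d\tau/\tau$ provides a
convex function $\psi\in C^2([0,\infty))$ such that
\[
\psi=0\ \text{ near }0,\qquad\psi'=1\ \text{ on }[\eps^2,\infty),\qquad
\tau\psi''(\tau)\leq\sqrt\eps/C_{\eps,M}.
\]
Then $0\leq\psi'\leq1$ and $\psi''(\Phi_i)|\cN\Phi_i|^2\leq R$. Set
\[
S:=R+M\sum_i\psi(\Phi_i).
\]
This function is $C^2$ near $O\times O$, because $\psi(\Phi_i)$ vanishes in a
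neighborhood of $\{\Phi_i=0\}$. Since $\Phi_i\leq2R$, we have
\begin{equation}\label{SR}
R\leq S\leq CMR .
\end{equation}
As $|U_i|\leq C\sqrt\Lambda|x-y|$, the bounds on $S$ in \eqref{keyeq} follow.

\medskip
Step 4. \emph{Absorbing $E$.}\\
Fix $(x,y)\in O\times O$ and let $J$ be the set of indices $i$ such that
$t_i\geq\eps$ and $|U_i|\geq P_i$. Put $\theta_i:=\psi'(\Phi_i)U_i/\Phi_i$, with
$\theta_i=0$ if $\Phi_i=0$. Then $|\theta_i|\leq1$. For $i\in J$ we have
$\Phi_i\geq P_i\geq\eps^{3/2}$, so $\psi'(\Phi_i)=1$ and $\theta_i^2\geq1/2$.
Moreover, for such $i$, \eqref{s3} gives
$|\Delta h'(d_i)|\geq(\Delta\sqrt{d_i})^2/(4R)$. Hence \eqref{LR} and
\eqref{LPhi} yield
\begin{equation}\label{LS}
\cL S\leq CM^2\Lambda R+\frac{CE}R
-\frac{cM}R\sum_{i\in J}\mu_i^+\,(\Delta\sqrt{d_i})^2 .
\end{equation}
By \eqref{LR} and \eqref{NPhi},
\[
\Big|\cN S-M\sum_i\theta_iG_is_i\Big|^2\leq CM^2\Lambda R^2+CE .
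\]
We apply \eqref{S3} at $x$ with $\xi_i=\theta_iG_i$ and recall from \eqref{basic}
that $d_i(x)G_i^2\leq R^2$. This gives
\[
|\cN S|^2\geq cM^2\sum_{i\in J}|s_i|^2G_i^2-CM^2\Lambda R^2-CE .
\]
By \eqref{SR}, $|\cN S|^2/S\geq|\cN S|^2/(CMR)$. Together with \eqref{LS} we
obtain
\begin{equation}\label{almost}
\cL S-\frac{|\cN S|^2}{2S}\leq CM^2\Lambda R+\frac{CE-cM\mathcal D}R,\qquad
\mathcal D:=\sum_{i\in J}\Big(\mu_i^+(\Delta\sqrt{d_i})^2+|s_i|^2G_i^2\Big).
\end{equation}

We claim that
\begin{equation}\label{ED}
E\leq C\Lambda R^2+C\mathcal D .
\end{equation}
It suffices to bound $(\Delta\sqrt{d_i})^2+|s_i|^2G_i^2$ for each $i$. If
$i\in J$, the second inequality in \eqref{S2} and \eqref{basic} give
\[
\kappa(\Delta\sqrt{d_i})^2\leq(\mu_i^++|s_i|^2)(\Delta\sqrt{d_i})^2\leq\mathcal D,
\]
and clearly $|s_i|^2G_i^2\leq\mathcal D$. If $i\notin J$, it is enough to bound
$G_i^2$. When $t_i<\eps$ we have $G_i^2\leq\Lambda t_i\leq\Lambda R^2$. When
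$t_i\geq\eps$ and $|U_i|<P_i$, \eqref{basic} gives
$G_i^2\leq m_i^2R^2/t_i\leq2\Lambda R^2$. This proves \eqref{ED}.

The constants in \eqref{almost} and \eqref{ED} do not depend on $M$. We can thus
fix $M$ so large that, after inserting \eqref{ED} in \eqref{almost}, the
coefficient of $\mathcal D$ is negative. Then, by \eqref{chain},
\[
\cL\sqrt S=\frac1{2\sqrt S}\Big(\cL S-\frac{|\cN S|^2}{2S}\Big)
\leq CM^2\Lambda\sqrt S .\qedhere
\]
\end{proof}

\subsection{Removing the logarithm}

The factor $\Lambda$ in \eqref{keyeq} is a loss of Osgood type. We remove it by
averaging over many scales.

\begin{proof}[Proof of Proposition \ref{polar}]
Take $O$ and $S$ from Lemma \ref{key}. Put $T:=\eps^{-1/16}$ and
\[
\Theta(\tau):=\frac1{\log T}\,\log\frac{1+\tau}{1+\tau/T},\qquad\tau\geq0 .
\]
The function $\Theta$ is increasing and concave, takes values in $[0,1]$, and
satisfies
\[
\Theta(\tau)\leq\frac\tau{\log T},\qquad
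\Theta(T)\geq1-\frac{\log2}{\log T},\qquad
\tau\Theta'(\tau)\leq\frac{\min\{1,\tau,T/\tau\}}{\log T}.
\]
Let $\tau:=\eps^{-1/8}\sqrt S$ and $\Psi_\eps:=\Theta(\tau)$. Since
$\Lambda=16\log T$, concavity and \eqref{keyeq} give
\[
\cL\Psi_\eps\leq16\,C_0\min\{1,\tau,T/\tau\}.
\]
If $|x-y|\leq\eps$, then $\tau\leq C\eps^{1/8}$. If $|x-y|\geq\delta>0$, then
$T/\tau\leq\eps^{1/16}/\sqrt\delta$. So, starting from $\eps_0:=\eta$, we can
choose successively $\eps_0>\eps_1>\dots>\eps_k$ such that, for $j=1,\dots,k$ and
all $\al$,
\begin{align*}
&\Psi_{\eps_j}\leq\eta\ \text{ and }\ \cL\Psi_{\eps_j}\leq\eta/2
&&\text{if }|x-y|\leq\eps_j,\\
&\Psi_{\eps_j}\geq1/2\ \text{ and }\ \cL\Psi_{\eps_j}\leq\eta/2
&&\text{if }|x-y|\geq\eps_{j-1}.
\end{align*}
At a given point, at most one index $j$ satisfies $\eps_j<|x-y|<\eps_{j-1}$.
Hence $\Psi:=k^{-1}\sum_{j=1}^k\Psi_{\eps_j}$ satisfies
$\cL\Psi\leq\eta/2+16C_0/k$, and it has all the required properties if
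$k\geq32C_0/\eta$.
\end{proof}

\section{The comparison principle}\label{sec:comp}

\subsection{The difference of a subsolution and a supersolution}

We first prove a local statement, which will also be used for the ergodic
problem.

\begin{proposition}\label{difference}
Assume \emph{(S)} and let $\lambda,c_1,c_2\in\R$. Let $u\in USC(K)$ and
$v\in LSC(K)$ satisfy $\lambda u+H[u]\leq c_1$ and $\lambda v+H[v]\geq c_2$ on
$K$. Then $w:=u-v$ satisfies
\[
\lambda w+\cM[w]\leq c_1-c_2\qquad\text{on }K .
\]
\end{proposition}

\begin{proof}
Let $w-\varphi$ have a local maximum at $x_0\in K$. We may assume that the
maximum is strict and global on the set $O$ of Proposition \ref{polar}, by adding
$|x-x_0|^4$ to $\varphi$ and shrinking $O$. Put
\[
f(x,y):=u(x)-v(y)-\varphi(x),\qquad
k:=1+4\Big(\max_{O\times O}f-f(x_0,x_0)\Big).
\]
For $\eta<1/4$, let $(x_\eta,y_\eta)$ maximize $f-k\Psi$ on $O\times O$. The
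maximum is at least $f(x_0,x_0)-k\eta$, while $f-k\Psi<f(x_0,x_0)-k/4$ where
$|x-y|\geq\eta$. Thus $|x_\eta-y_\eta|<\eta$ and
$f(x_\eta,y_\eta)\geq f(x_0,x_0)-k\eta$. By upper semicontinuity and strictness,
as $\eta\to0$,
\[
x_\eta,\,y_\eta\to x_0,\qquad u(x_\eta)-v(y_\eta)\to w(x_0).
\]

Let $F(x,y):=\varphi(x)+k\Psi(x,y)$ and let $\eta$ be small. We use
\cite[Theorem 3.2]{CIL}, which holds on locally compact sets and for any $C^2$
function $F$. For each $\delta>0$ it gives symmetric matrices $X,Y$ with
\[
(D_xF,X)\in\overline J^{2,+}_Ku(x_\eta),\quad
(-D_yF,Y)\in\overline J^{2,-}_Kv(y_\eta),\quad
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\leq D^2F+\delta(D^2F)^2,
\]
the derivatives being taken at $(x_\eta,y_\eta)$. In particular, uniformly in
$\al$,
\[
\tr(a(x_\eta,\al)X)-\tr(a(y_\eta,\al)Y)\leq\tr(\Sigma\Sigma^TD^2F)+O(\delta).
\]
Subtracting the two viscosity inequalities and letting $\delta\to0$, we find
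\[
\lambda\big(u(x_\eta)-v(y_\eta)\big)\leq c_1-c_2+\sup_{\al\in A}
\Big(L_\al\varphi(x_\eta)+k\,\cL_\al\Psi(x_\eta,y_\eta)
+l(x_\eta,\al)-l(y_\eta,\al)\Big).
\]
Here $\cL_\al\Psi\leq\eta$ and $k$ does not depend on $\eta$. Letting $\eta\to0$
gives $\lambda w(x_0)+\cM[\varphi](x_0)\leq c_1-c_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
(i) The function $V:=\log(1+|x|^2)$ satisfies $L_\al V\leq C$. Let $w=u-v$. At a
maximum point of $w-\eps V$, Proposition \ref{difference} gives
$\lambda w\leq C\eps$. Hence $w\leq\eps V+C\eps/\lambda$ on $K$, and we let
$\eps\to0$.

(ii) We regard $t$ as a further state variable, with drift $-1$ and no noise.
Condition (S) then holds on $K\times(0,T)$, so $w=u-v$ satisfies
$w_t+\cM[w]\leq0$ there. Take $p$ larger than the order of growth of $u$ and $v$,
and then $C$ so large that $V:=e^{Ct}(1+|x|^2)^p+(T-t)^{-1}$ satisfies
$V_t+\cM[V]>0$ pointwise. If $w-\eps V$ were positive somewhere, it would attain
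its maximum at a point with $0<t<T$, which is impossible. Let $\eps\to0$.

(iii) By \eqref{inv}, a $C^2$ function that satisfies $\lambda u+H[u]\leq0$
pointwise on a relatively open subset of $K$ is a viscosity subsolution there,
and likewise for supersolutions. In Perron's method \cite[Section 4]{CIL} the
openness of the domain serves only to ensure this property. So the method applies
between the constants $\pm\|l\|_\infty/\lambda$, and (i) gives continuity and
uniqueness.
\end{proof}

\subsection{The case of smooth coefficients}

\begin{proof}[Proof of Proposition \ref{smooth}]
Let $x_0\in\oO$ and let $d_1,\dots,d_N$ be the defining functions that vanish at
$x_0$. Complete them to smooth coordinates $z=\zeta(x)=(d_1,\dots,d_N,z')$, and
set $\hat a(z):=D\zeta\,a\,D\zeta^T$. For $i\leq N$, the $i$-th row and column of
$\hat a$ vanish on $\{z_i=0\}$. Hence $\hat a_{ij}/z_i$ is of class $C^3$ for
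$i\leq N$, and $\hat a_{ij}/(z_iz_j)$ is of class $C^2$ for distinct $i,j\leq N$.

For $\omega\in\R^N$ near $0$, with no restriction on signs, let
$Q:=\operatorname{diag}(\omega_1,\dots,\omega_N,1,\dots,1)$ and
\[
\tilde a(\omega,z'):=Q^{-1}\,\hat a(\omega_1^2,\dots,\omega_N^2,z')\,Q^{-1}.
\]
Each entry of $\tilde a$ is a $C^2$ function of
$(\omega_1^2,\dots,\omega_N^2,z')$ multiplied by $1$, $\omega_i$ or
$\omega_i\omega_j$. Thus $\tilde a$ extends to a nonnegative $C^2$ matrix on a
full neighborhood of $(0,z'(x_0))$. The square root of a nonnegative $C^2$ matrix
on an open set is locally Lipschitz, with a constant controlled by the $C^2$ norm
(apply \cite[Theorem 5.2.3]{SV} after a cutoff). Taking $\omega_i=\sqrt{d_i(x)}$,
we define
\[
\sigma:=(D\zeta)^{-1}Q\,\tilde a^{1/2},\qquad s_i:=\tilde a^{1/2}e_i .
\]
Then $\sigma\sigma^T=a$, $\sigma^TDd_i=\sqrt{d_i}\,s_i$, and \eqref{S1} holds. For
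distinct $i,j\leq N$ we have $s_i\cdot s_j=\tilde a_{ij}=O(\sqrt{d_id_j})$, which
gives \eqref{S3}. Finally, $L_\al d_i$ is Lipschitz and
$|s_i|^2=a\,Dd_i\cdot Dd_i/d_i$, so \eqref{S2} follows from \eqref{faces}, with a
smaller $\kappa$.

To check \eqref{inv}, let $\varphi$ have a local maximum on $\oO$ at $x_0$. Then
$D\varphi(x_0)=-\sum_{i\leq N}\lambda_iDd_i(x_0)$ with $\lambda_i\geq0$. The
function $\tilde\varphi:=\varphi+\sum_i\lambda_id_i$ has zero gradient at $x_0$,
and its Hessian is nonpositive on the tangent space of $\{d_1=\dots=d_N=0\}$. This
space contains the range of $a(x_0,\al)$. Hence $L_\al\tilde\varphi(x_0)\leq0$,
and $L_\al\varphi(x_0)\leq-\sum_i\lambda_iL_\al d_i(x_0)\leq0$.
\end{proof}

\begin{remark}
The second inequality in \eqref{S2} cannot be dropped, even for a single operator
with linear $a$ and Lipschitz $b$. On $K=\{(x,z):x\in\R^2,\ z\geq0\}$ consider
\[
L=z\,(\partial_{x_1}^2+\partial_{x_2}^2)+|x|\,\partial_z .
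\]
Here $d=z$, $s=0$ and $Ld=|x|$. Condition \eqref{inv} holds, and so does (S),
except that the inequality in question fails at the origin.

Let $\varrho:=(|x|^2+z^{4/3})^{1/4}$. Away from the origin it is smooth in $x$ and
$C^1$ in $z$, and a computation gives $L\varrho\geq z/(4\varrho^3)$. The function
$L(z/\varrho^2)$ is continuous away from the origin and equals $1$ on $\{z=0\}$.
Both $L\varrho$ and $L(z/\varrho^2)$ are invariant under
$(x,z)\mapsto(\theta^2x,\theta^3z)$. By compactness of $\{\varrho=1\}$, there are
$\delta,c>0$ such that $V:=\varrho+\delta z/\varrho^2$ satisfies $LV\geq c$ on
$K\setminus\{0\}$. Set $V(0)=0$.

The function $u:=V+ct$ is a continuous subsolution of $u_t-Lu=0$ on
$K\times(0,T)$. At the origin there is nothing to check, since
$V(x,0)=|x|^{1/2}$ cannot be touched from above there. Now let $v:=0$ when
$(x,z)=0$, and $v:=Ce^{Ct}(1+|x|^2+z^2)$ elsewhere. The coefficients of $L$ vanish
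at the origin, so for large $C$ the function $v$ is a lower semicontinuous
supersolution, with $u\leq v$ at $t=0$. But $u(0,t)=ct>0=v(0,t)$. Thus the
conclusion of Theorem \ref{comparison}(ii) fails.
\end{remark}

\section{An application to pathwise uniqueness}\label{sec:path}

\begin{proof}[Proof of Theorem \ref{pathwise}]
Consider the stopping time $\tau:=\inf\{t\geq0:X_t\neq X'_t\}$. By continuity,
$X_\tau=X'_\tau$ on $\{\tau<\infty\}$. Countably many of the relative interiors
$O^\circ$ of the sets in Proposition \ref{polar} cover $K$. So it suffices to show
that, for each of them, the event $\mathcal E:=\{\tau<\infty,\ X_\tau\in O^\circ\}$
is null.

Let $\tau'$ be the first time after $\tau$ at which $X$ or $X'$ is outside
$O^\circ$. Then $\tau'>\tau$ on $\mathcal E$. Fix $t>0$ and put
$\vartheta:=(\tau+t)\wedge\tau'$. It\^o's formula between $\tau$ and $\vartheta$
gives
\[
\tfrac12\,\mathbb P\big(\mathcal E,\ |X_\vartheta-X'_\vartheta|\geq\eta\big)
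\leq\E\big[\mathbf 1_{\mathcal E}\Psi(X_\vartheta,X'_\vartheta)\big]
\leq\eta+\eta t .
\]
Letting $\eta\to0$, we get $X_\vartheta=X'_\vartheta$ almost surely on
$\mathcal E$. Since this holds for all rational $t>0$, the two paths agree on
$[\tau,\tau')$ almost surely on $\mathcal E$. By the definition of $\tau$, this
forces $\mathbb P(\mathcal E)=0$.
\end{proof}

\begin{corollary}\label{examples}
Pathwise uniqueness holds for each of the following equations.
\begin{enumerate}
\item[(i)] Equation \eqref{swart}, in every dimension, for every $c\geq0$ and
every initial point in the closed ball.
\item[(ii)] The Wright--Fisher system on the simplex
$\{x\in[0,1]^n:\sum_ix_i=1\}$,
\[
dX^i=b_i(X)\,dt+\sum_{j\neq i}\sqrt{2X^iX^j}\,dW^{ij},\qquad W^{ji}=-W^{ij},
\]
where $(W^{ij})_{i<j}$ are independent Brownian motions, $b$ is Lipschitz,
$\sum_ib_i=0$, and $b_i\geq0$ on $\{x_i=0\}$.
\item[(iii)] The branching system on $[0,\infty)^n$,
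\[
dX^i=b_i(X)\,dt+\sqrt{2\gamma_i(X)\,k_i(X)\,X^i}\,dW^i,
\]
where $b_i$ and $\gamma_i>0$ are locally Lipschitz, each $k_i$ is either $1$ or a
sum of some of the coordinates, $b_i\geq0$ on $\{x_i=0\}$, and $b_i>0$ on
$\{x_i=k_i=0\}$.
\item[(iv)] The Wishart equation on nonnegative symmetric $p\times p$ matrices,
$p\geq2$,
\[
dX=\nu I\,dt+\sqrt X\,dW+dW^T\sqrt X,
\]
where $W$ is a $p\times p$ Brownian matrix, $\nu\geq p-1$ and
$\operatorname{rank}X_0\geq p-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) At a boundary point take $d=1-|x|^2$. Then $\sigma=\sqrt d\,I$, $s=-2x$ and
$Ld=2c|x|^2-2nd$, so (S) holds. In the interior the coefficients are locally
Lipschitz.

(ii), (iii) Take for the $d_i$ the coordinates $x_i$ that vanish at $x_0$. Then
$Ld_i=b_i\geq-Cx_i$ near $x_0$. In (ii) the entries of $s_i$ are $0$ or
$\pm\sqrt{x_j}$, with $|s_i|^2=1-x_i$ and $s_i\cdot s_j=-\sqrt{x_ix_j}$ for
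$i\neq j$. In (iii) the vectors $s_i=\sqrt{\gamma_ik_i}\,e_i$ are orthogonal, and
$\sqrt{k_i}$ is a Lipschitz function of $(\sqrt{x_1},\dots,\sqrt{x_n})$. In both
cases (S) follows.

(iv) Let $K$ be the locally closed set of nonnegative matrices of rank at least
$p-1$. At an invertible matrix the coefficients are smooth. Near a matrix of rank
$p-1$, the least eigenvalue $d=\lambda_1$ and its eigenprojection $\Pi$ are
smooth, and so is $\sqrt X-\sqrt d\,\Pi$. The martingale part of $d$ is
$2\sqrt d\,\tr(\Pi\,dW)$, so $s=\sqrt2\,\Pi$. Its drift is (see \cite{Bru})
\[
Ld=\nu+\sum_{j>1}\frac{\lambda_1+\lambda_j}{\lambda_1-\lambda_j}=\nu-p+1+O(d).
\]
Hence (S) holds on $K$. It remains to see that a solution starting in $K$ stays
in $K$.

We use McKean's observation that a continuous local martingale, plus a drift with
locally bounded negative part, cannot tend to $-\infty$ in finite time. By It\^o's
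formula, if $Y$ is a principal $k\times k$ submatrix of $X$, then $\log\det Y$ has
drift $(\nu-k-1)\tr Y^{-1}$ while $Y$ is invertible, and $\det Y$ has drift
$(\nu-k+1)\tr\operatorname{adj}Y$. Let $\pi_k$ be the sum of the principal
$k\times k$ minors of $X$, with $\pi_0=1$ and $\pi_{-1}=0$. If $p\geq3$, some
principal minor of order $p-2$ is positive at time $0$, and its logarithm has
nonnegative drift. Thus $\pi_{p-2}>0$ at all times. The process $\pi_{p-1}$ has
drift $2(\nu-p+2)\pi_{p-2}$, and its quadratic variation has density
\[
4\sum_i\lambda_i\Big(\frac{\partial\pi_{p-1}}{\partial\lambda_i}\Big)^2
=4\big(\pi_{p-1}\pi_{p-2}+3\pi_p\pi_{p-3}\big).
\]
So the drift of $\log\pi_{p-1}$ is
\[
2(\nu-p+1)\frac{\pi_{p-2}}{\pi_{p-1}}-6\,\frac{\pi_p\pi_{p-3}}{\pi_{p-1}^2}
\geq-6\,\frac{\pi_{p-3}}{\pi_{p-2}},
\]
where we used Newton's inequality $\pi_p\pi_{p-2}\leq\pi_{p-1}^2$. The right-hand
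side is bounded on bounded time intervals. Hence $\pi_{p-1}$ stays positive, that
is, $X_t\in K$ for all $t$.
\end{proof}

By \cite{YW}, pathwise uniqueness and weak existence give a unique strong
solution. Weak existence is known for (i) and (iv) in the whole range of
parameters above, see \cite{Sw} and \cite{Bru,CFMT}. Our argument does not cover
Wishart processes started from a matrix of rank less than $p-1$.

\section{The ergodic equation in invariant domains with corners}\label{sec:ergo}

In this section we prove Theorem \ref{ergodic}, and its assumptions are in force
throughout. By \eqref{inward} and \eqref{S1}, the operators $L_\al$ are uniformly
elliptic on compact subsets of $\Omega$. We use two classical consequences. A
subsolution of $\cM[w]=0$ that attains its maximum in $\Omega$ is constant in
$\Omega$ \cite{BD}. A uniformly bounded family of continuous functions satisfying
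$\cM[w]\leq C$ and $\cM[-w]\leq C$ is locally equicontinuous in $\Omega$, by the
Krylov--Safonov estimate \cite{Tr}.

\subsection{The Liouville property}

\begin{proposition}\label{liouville}
If $w\in USC(\oO)$ satisfies $\cM[w]\leq0$ on $\oO$, then $w$ is constant.
\end{proposition}

\begin{proof}
Let $Z$ be the set of maximum points of $w$. Choose $z\in Z$ at which the number
of vanishing $d_i$ is least, and suppose that $d_i(z)=0$ for some $i$. Near $z$,
only the defining functions that vanish at $z$ can vanish. By minimality, $d_i=0$
on $Z\cap O$ for a small compact neighborhood $O$ of $z$ in $\oO$. It follows that
maximum points $x_j$ of $jw+d_i-|x-z|^4$ on $O$ converge to $z$ as $j\to\infty$.
The viscosity inequality gives
\[
\inf_{\al\in A}L_\al\big(d_i-|x-z|^4\big)(x_j)\leq0,
\]
and in the limit $\inf_\al L_\al d_i(z)\leq0$. This contradicts \eqref{inward}.
Hence $z\in\Omega$, and $w=\max w$ in $\Omega$ by the Strong Maximum Principle. By
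upper semicontinuity the same is true on $\oO$.
\end{proof}

\subsection{The small discount limit}

We follow the scheme of \cite{AL,BCR}. The boundary barriers of \cite{BCR} are
not available here, and Proposition \ref{difference} takes their place.

\begin{proof}[Proof of Theorem \ref{ergodic}]
The first assertion is Proposition \ref{liouville}. We use half-relaxed limits
relative to $\oO$, which preserve viscosity inequalities on $\oO$
\cite[Section 6]{CIL}.

\medskip
Step 1. \emph{Uniqueness.}\\
Let $(c_1,\chi_1)$ and $(c_2,\chi_2)$ solve \eqref{cell}, with $c_1\leq c_2$. By
Proposition \ref{difference}, $\cM[\chi_1-\chi_2]\leq c_1-c_2\leq0$ on $\oO$. So
$\chi_1-\chi_2$ is constant, and the same inequality then gives $c_1=c_2$.

\medskip
Step 2. \emph{A bound on the oscillation.}\\
By comparison with constants, $|\lambda u_\lambda|\leq\|l\|_\infty$. Therefore
\begin{equation}\label{pucci}
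\cM[u_\lambda]\leq2\|l\|_\infty,\qquad\cM[-u_\lambda]\leq2\|l\|_\infty
\qquad\text{on }\oO .
\end{equation}
Suppose that $\omega_\lambda:=\max u_\lambda-\min u_\lambda\to\infty$ along a
sequence, and put $w_\lambda:=(u_\lambda-\min u_\lambda)/\omega_\lambda$. Along a
subsequence, $w_\lambda$ converges locally uniformly in $\Omega$ to some $w$. The
upper half-relaxed limits of $w_\lambda$ and of $1-w_\lambda$ are subsolutions of
$\cM=0$ on $\oO$, and both have maximum $1$. By Proposition \ref{liouville} both
are identically $1$. Then $w=1$ and $1-w=1$ in $\Omega$, a contradiction. Hence
$\omega_\lambda$ is bounded.

\medskip
Step 3. \emph{Convergence.}\\
Let $v_\lambda:=u_\lambda-u_\lambda(\tilde x)$. By Step 2 and \eqref{pucci}, every
sequence $\lambda\to0$ has a subsequence along which $\lambda u_\lambda$ converges
uniformly on $\oO$ to a constant $-c$, and $v_\lambda$ converges locally uniformly
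in $\Omega$. The half-relaxed limits $\overline v$ and $\underline v$ along this
subsequence are a subsolution and a supersolution of \eqref{cell}. By Propositions
\ref{difference} and \ref{liouville}, $\overline v-\underline v$ is constant on
$\oO$. It vanishes in $\Omega$, hence everywhere. So $v_\lambda$ converges
uniformly on $\oO$ to a continuous solution of \eqref{cell} that vanishes at
$\tilde x$. By Step 1 the limits do not depend on the subsequence.
\end{proof}

\begin{remark}
Consider the Bellman case and the problem of minimizing
$\E\int_0^\infty e^{-\lambda t}l(X_t,\al_t)\,dt$ over the trajectories of
\eqref{sys} in $\oO$. In any formulation in which the Dynamic Programming
Principle holds, the semicontinuous envelopes of the value function are a
subsolution and a supersolution of \eqref{disc} on all of $\oO$, because
trajectories are neither stopped nor reflected at the boundary. Theorem
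\ref{comparison} then identifies the value function with $u_\lambda$, and $-c$ is
the limit of the normalized optimal costs. This is the reason for imposing the
equation up to the boundary.
\end{remark}

\end{document}
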